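\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\sE}{{\mathcal E}}
\newcommand{\sH}{{\mathcal H}}
\newcommand{\sK}{{\mathcal K}}
\newcommand{\sN}{{\mathcal N}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fq}{{\mathfrak q}}
\newcommand{\wh}{\widehat}
\newcommand{\ov}{\overline}
\newcommand{\RG}{{\mathbf R}\Gamma}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}

\begin{document}
\title{On the $K$-regularity and the depth of Noetherian rings}
\author{Claude}
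\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every $K_2$-regular Noetherian ring is normal, and that an
excellent local ring of depth $t$ is regular if it is
$K_{2t+2}$-regular. This gives a form of Vorst's conjecture whose bound
does not depend on the dimension. There is no assumption on the
characteristic or on the residue fields, and resolution of
singularities is not used.
\end{abstract}

\maketitle

\section{Introduction}
The $K$-groups of a regular ring do not change when one adjoins
polynomial variables, and it is an old problem to decide how much
regularity can be recovered from this property. A commutative ring $R$
is called {\sl $K_n$-regular} if $K_n(R) \to K_n(R[T_1, \dots, T_s])$
is bijective for all $s$. The basic prediction is the following.

\begin{conj}[Vorst, \cite{Vorst}]\label{conj:Vorst}
A $K_{d+1}$-regular ring of dimension $d$ which is essentially of finite
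type over a field is regular.
\end{conj}

Corti\~nas, Haesemeyer and Weibel \cite{CHW} proved this in
characteristic zero. Over perfect fields of positive characteristic it
is due to Geisser and Hesselholt \cite{GH2}, who assumed resolution of
singularities, and to Kerz, Strunk and Tamme \cite{KST} in general.

After localization, the conjecture says that a $K_n$-regular ring
satisfies Serre's condition $(R_{n-1})$. This paper is about the
companion problem: does $K$-regularity force Serre's conditions $(S_i)$?
More precisely, can the dimension in Vorst's bound be replaced by a
function of the depth? The closest earlier result is the theorem of
Haesemeyer and Weibel \cite{HW} that a $K_2$-regular affine variety in
characteristic zero is normal. Bounds independent of the dimension are
also known for some special singularities, namely local complete
intersections in characteristic zero \cite{Shen}, toric varieties
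\cite{HHW} and complex quotient singularities \cite{SS}. We know of no
general result in the literature on $(S_2)$ in positive or mixed
characteristic, or on $(S_i)$ for $i \ge 3$. We answer the question in
all characteristics.

\begin{thm}\label{thm:main}
A Noetherian local ring $R$ of depth $t$ is regular in each of the
following cases. \\
$(i)$ \ $t \le 1$ and $R$ is $K_2$-regular. \\
$(ii)$ \ $R$ is universally catenary and $K_{2t+2}$-regular. \\
$(iii)$ \ $R$ is universally catenary, contains a field and is
$K_{2t+1}$-regular.
\end{thm}

Excellent rings and quotients of Cohen-Macaulay rings are universally
catenary. Since $K_n$-regularity passes to localizations, the theorem
and Serre's normality criterion give the following.

\begin{cor}\label{cor:main}
Every $K_2$-regular Noetherian ring is normal. A $K_n$-regular
universally catenary ring satisfies $(S_{\lfloor n/2 \rfloor})$, and it
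satisfies $(S_{\lceil n/2 \rceil})$ if it contains a field.
\end{cor}

For example, an affine variety over any field with a singular point of
depth two is never $K_5$-regular, however large its dimension. The bound
in $(i)$ is optimal, because a node is $K_1$-regular. We do not claim
that the bounds in $(ii)$ and $(iii)$ are optimal. In particular, we do
not prove that $K_{t+1}$-regularity suffices when $t \ge 2$, so the
theorem does not contain Conjecture~\ref{conj:Vorst}.

The proof uses the cyclotomic trace to show that a $K_n$-regular ring
satisfies $cdh$-descent for Hochschild homology in degrees below $n$.
On the blow-up of the closed point, a product of $k$ differentials of
elements of the maximal ideal absorbs a pole of order $k-1$. On the
other hand, a singular ring of depth $t$ has a non-zero local cohomology
class with a pole of order at most $t-1$. This class is therefore killed
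by all products of $t$ such differentials. A division argument over
valuation rings shows that this is impossible.

\section{Hochschild homology and the $cdh$-topology}
In this section, we fix notation and collect some standard facts. Tensor
products of complexes and of spectra are derived. A spectrum is {\sl
$n$-connective} if its homotopy groups vanish in degrees less than $n$.

For a map of commutative rings $T \to C$, let $HH(C/T)$ be the derived
Hochschild homology, and put $HH(C) = HH(C/\Z)$. It is a connective
$E_\infty$-algebra over $C$ with a natural augmentation to $C$, and it
extends to schemes by Zariski descent. The fiber of the augmentation
maps naturally to the shifted cotangent complex $L_{C/T}[1]$, with
$2$-connective fiber. In particular, $\pi_1 HH(C) = \Omega^1_C$ is the
module of absolute differentials. If $C = T/J$, the fiber of the
augmentation is $2$-connective with $\pi_2 = J/J^2$. For ring maps
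$C \leftarrow R \to R' \leftarrow T$, one has
\begin{equation}\label{eqn:base}
HH(C) \otimes_{HH(R)} HH(R'/T) \simeq HH(C \otimes_R R'/T).
\end{equation}
If $S = \Z[y_1, \dots, y_e]$, then $HH(S)$ is the dg algebra
$S \otimes \Lambda$ with zero differential. Here $\Lambda$ is the
exterior algebra over $\Z$ on the classes $dy_1, \dots, dy_e$ of degree
one.

\begin{lem}\label{lem:contract}
Let $V$ be an $R$-algebra and $\delta : R \to V$ a derivation. There is
a $V$-linear operator $\iota_\delta$ of degree $-1$ on
$\pi_*(HH(R) \otimes_R V)$ such that
\[
\iota_\delta(dy \cdot z) + dy \cdot \iota_\delta(z) = \delta(y) z
\quad \text{for all } y \in R \text{ and all } z.
\]
\end{lem}
\begin{proof}
On the Hochschild complex with coefficients in $V$, put
\[
\iota_\delta\left(v[r_1| \cdots |r_a]\right) =
v\delta(r_1)[r_2| \cdots |r_a].
\]
This anticommutes with the differential by the Leibniz rule. Since
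multiplication by $dy$ is the shuffle product with $[y]$, the identity
holds on chains. For the derived theory, apply this termwise to a
simplicial resolution of $R$ by polynomial rings.
\end{proof}

Let $(R, \fm, \kappa)$ be a local ring and let $p \ge 0$ be the
characteristic of $\kappa$. As $\kappa$ is separable over its prime
field, we have an injection
\begin{equation}\label{eqn:conormal}
d : \fm/(\fm^2 + pR) \hookrightarrow \Omega^1_R/\fm\Omega^1_R .
\end{equation}

Now let $R$ be Noetherian of finite dimension and put $X = \Spec R$.
For a presheaf of spectra $\sE$ on separated $X$-schemes of finite
type, let $\sE_{cdh}$ be its $cdh$-sheafification, and put
\[
\Delta(\sE) = \fib\left(\sE(X) \to \sE_{cdh}(X)\right).
\]
By \cite{Voev}, a presheaf is a $cdh$-sheaf if and only if it vanishes
on the empty scheme and takes Nisnevich squares and abstract blow-up
squares to Cartesian squares. These conditions are stable under
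colimits of presheaves of spectra. Hence $\Delta$ commutes with all
colimits.

Equivalences of $cdh$-sheaves can be tested on the stalks at henselian
valuation rings over $R$, fields included (\cite{Voev}, \cite{GK}). In
particular, $\Delta(\sE)$ depends only on the restriction of $\sE$ to
affine schemes. If $\sE$ is defined on all $R$-algebras and commutes
with filtered colimits, the stalk of $\sE_{cdh}$ at such a valuation
ring $V$ is $\sE(V)$.

\section{$cdh$-Descent for $HH$ in low degrees}
In this section, we pass from $K$-regularity to Hochschild homology. In
characteristic zero this was done in \cite{CHW}. The method of proving
$cdh$-descent for the fiber of a trace map comes from \cite{CHSW}. It
was carried over to characteristic $p$, assuming resolution of
singularities, in \cite{GH1} and \cite{Krishna}. We use the general form
due to Land and Tamme. The results we need are the following.

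\begin{enumerate}
\item[(K1)] If $R$ is $K_n$-regular, then so are its localizations, and
$R$ is $K_i$-regular for $i \le n$ (\cite{Vorst}, \cite[V.8]{Kbook}).
The fiber of the map $K(R) \to KH(R)$ to homotopy $K$-theory is then
$(n+1)$-connective \cite[IV.12.3]{Kbook}.
\item[(K2)] $KH$ is a $cdh$-sheaf \cite{Cisinski}. The map $K \to KH$ is
an equivalence on polynomial rings over valuation rings (\cite{KM},
\cite{KST}).
\item[(K3)] Let $G$ be a localizing invariant of $\Z$-linear categories
which is {\sl truncating}, that is, $G(B) \simeq G(\pi_0B)$ for every
connective $E_1$-algebra $B$ over $\Z$. Then $G$ satisfies $cdh$-descent
\cite[Appendix~A]{LT}.
\item[(K4)] Consider a map of connective $E_1$-algebras over $\Z$ which
is bijective on $\pi_0$. Its relative $K$-theory is rationally the
suspension of relative cyclic homology \cite{Goodwillie}, and modulo a
prime $p$ it is relative $TC/p$ \cite{DGM}. Both cyclic homology and
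$TC/p$ commute with geometric realizations of connective algebras (see
\cite[\S 2]{CMM} for $TC/p$).
\item[(K5)] Naturally in the ring $C$, the spectrum $THH(C)$ is the
colimit over $j$ of $\Omega^{j+1} \widetilde{K}(C \oplus C[j])$, where
$\widetilde{K}$ is $K$-theory relative to $C$ \cite{DM}.
\end{enumerate}

\begin{thm}\label{thm:descent}
Let $R$ be a $K_n$-regular Noetherian ring of finite dimension. Then the
fiber of $HH(R) \to HH_{cdh}(R)$ is $n$-connective.
\end{thm}
\begin{proof}
For a simplicial commutative ring $A$, let $K^A$ be the presheaf
$Y \mapsto K({\rm Perf}(Y) \otimes_{\Z} A)$. Suppose first that $A$ is a
polynomial ring over $\Z$. By (K2), the natural map $K^A \to KH$ is an
equivalence on stalks and identifies $KH$ with $(K^A)_{cdh}$. Since
$R \otimes A$ is $K_n$-regular, $\Delta(K^A)$ is $(n+1)$-connective by
(K1).

Next let $A = \Z \oplus \Z[j]$ with $j \ge 1$. Choose a simplicial
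resolution $A_\bullet$ of $A$ by polynomial rings, with $A_i = \Z$ for
$i < j$. Consider the localizing invariant
\[
G({\mathcal C}) = {\rm cofib}\left( |K({\mathcal C} \otimes A_\bullet)|
\to K({\mathcal C} \otimes A) \right).
\]
For a connective algebra $B$, (K4) shows that the fiber of
$G(B) \to G(\pi_0B)$ vanishes rationally and modulo every prime. So $G$
is truncating, and $\Delta(G) = 0$ by (K3). It follows that
$\Delta(K^A) \simeq |\Delta(K^{A_\bullet})|$.

The cofiber of $\Delta(K) \to \Delta(K^{A_i})$ is $(n+1)$-connective for
all $i$ and is zero for $i < j$. Hence the cofiber of
$\Delta(K) \to \Delta(K^A)$ is $(n+1+j)$-connective. Passing to the
colimit over $j$ in (K5), we find that $\Delta(THH)$ is $n$-connective.
Finally, $HH \simeq THH \otimes_{THH(\Z)} \Z$, so that
$\Delta(HH) \simeq \Delta(THH) \otimes_{THH(\Z)} \Z$ is $n$-connective
too.
\end{proof}

\begin{cor}\label{cor:descent}
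Let $R$ be as in Theorem~\ref{thm:descent}. \\
$(i)$ For every connective $HH(R)$-module $M$, the spectrum
$\Delta(HH \otimes_{HH(R)} M)$ is $n$-connective. \\
$(ii)$ The map $HH(R) \to \tau_{<n}HH(R)$ factors $HH(R)$-linearly
through $HH_{cdh}(R)$. \\
$(iii)$ If $n \ge 1$, the map $R \to \RG_{cdh}(X, \sO)$ has an
$R$-linear left inverse.
\end{cor}
\begin{proof}
Part $(i)$ holds because $\Delta$ commutes with colimits. Part $(ii)$
holds because $\tau_{<n}HH(R) \simeq \tau_{<n}HH_{cdh}(R)$. For $(iii)$,
compose the map $\RG_{cdh}(X, \sO) \to HH_{cdh}(R)$ induced by
$\sO \to HH$ with the map to $\tau_{<1}HH(R) = R$.
\end{proof}

\section{$K_2$-regularity and normality}
In this section, we treat rings of depth at most one. We begin with a
lemma on tangent directions.

Let $(T, \fn)$ be a regular local ring with residue field $F$, and let
$\fp \neq \fn$ be a prime. In the blow-up of $\fn$, the strict transform
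of $V(\fp)$ meets the exceptional divisor. An $\ov{F}$-point of the
intersection is given by a non-zero $F$-linear map
$v : \fn/\fn^2 \to \ov{F}$ which kills $\fp$. We call such a $v$ a {\sl
tangent direction} of $\fp$. An element $g \in \fn^2$ defines a quadratic
form $q_g \in \fn^2/\fn^3$ on $\Hom_F(\fn/\fn^2, \ov{F})$, and we put
\[
\beta_g(v,w) = q_g(v+w) - q_g(v) - q_g(w).
\]

\begin{lem}\label{lem:tangent}
If $g \in \fn^2$ lies in $\fp^2T_{\fp}$ and $v$ is a tangent direction
of $\fp$, then $\beta_g(v, -) = 0$.
\end{lem}
\begin{proof}
Let $(T', \fn')$ be the local ring of the blow-up at the point defined
by $v$, and let $s \in \fn$ generate $\fn T'$. Write $g = s^2g'$. The
ring $T_{\fp}$ is a localization of the regular ring $T'$ in which $s$
is a unit, so $g' \in \fp^2T_{\fp}$. Then $g' \in \fn'^2$, for otherwise
$g'$ would be non-zero and $T'/(g')$ would be regular, and so would its
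localization $T_{\fp}/(g')$. Reducing modulo $s$, we see that $q_g$
vanishes to order at least two at the point $v$ of projective space.
This gives $\beta_g(v,-) = 0$.
\end{proof}

\begin{thm}\label{thm:normal}
A $K_2$-regular Noetherian local ring $(R, \fm, \kappa)$ of depth at
most one is regular.
\end{thm}
\begin{proof}
By (K1), the rings $R$ and $R[T_1]$ have the same units and the same
Picard group. So $R$ is reduced, and it is seminormal by \cite{Swan}. If
its depth is zero, it is a field. Suppose that $R$ has depth one and is
not a discrete valuation ring.

There is an element $b \notin R$ of the total ring of fractions with
$b\fm \subset R$. As $\fm$ is not principal, we have $b\fm \subset \fm$.
Thus $B = (\fm : \fm)$ is a finite reduced extension of $R$, different
from $R$, in which $\fm$ is an ideal. Put $L = B/\fm$. The rings $R$,
$B$, $\kappa$ and $L$ form an abstract blow-up square. If $b \in B$ and
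$b^2 \in \fm$, then $b^3 \in \fm$, so $b \in \fm$ by seminormality.
Hence $L$ is a finite reduced $\kappa$-algebra different from $\kappa$.

\smallskip
{\sl Case 1: $L$ is a purely inseparable field extension of $\kappa$.}
Let $p$ be its characteristic. Choose $b \in B \setminus R$ such that
$a = b^p$ lies in $R$, and put $c = pb \in \fm$. Then
$da = b^{p-1}dc$ in $\Omega^1_B$. Consider
\[
H = \fib\left(HH_{cdh}(R) \to HH_{cdh}(\kappa)\right) \simeq
\fib\left(HH_{cdh}(B) \to HH_{cdh}(L)\right).
\]
This is an $HH(B)$-module. The fibers of $HH(R) \to HH(\kappa)$ and of
$HH(B) \to HH(L)$ both have $\pi_0 = \fm$. So each $x \in \fm$ defines a
class $[x] \in \pi_0H$ which depends $B$-linearly on $x$, and
$da \cdot [x] = dc \cdot [b^{p-1}x]$. The map
$\Omega^1_R \to \pi_1HH_{cdh}(R)$ is injective by
Theorem~\ref{thm:descent}. Therefore $x\, da = (b^{p-1}x)\, dc$ in
$\Omega^1_R$, and
\begin{equation}\label{eqn:forms}
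dx \wedge da = d(b^{p-1}x) \wedge dc \quad \text{in } \Omega^2_R .
\end{equation}

Since $\dim_\kappa \fm/\fm^2 \ge 2$, \eqref{eqn:conormal} gives an
$x \in \fm$ and a derivation $\delta_1 : R \to \kappa$ with
$\delta_1(x) = 1$. The residue class of $a$ is not a $p$th power in
$\kappa$, so there is a derivation $\delta_2 : R \to \kappa$ with
$\delta_2(\fm) = 0$ and $\delta_2(a) = 1$. Now $\delta_1 \wedge \delta_2$
takes the value $1$ on the left side of \eqref{eqn:forms} and $0$ on the
right side. This is a contradiction.

\smallskip
{\sl Case 2: $L \otimes_\kappa \kappa^{\rm sep}$ is not local.}
Let $R'$ be the completion of the strict henselization of $R$. Write
$R' = T/I$ with $(T, \fn)$ regular local and $I \subset \fn^2$. Then
$B \otimes_R R'$ is a product $B_1 \times B_2$ of two non-zero rings.
The maximal ideal $\fm R'$ of $R'$ is an ideal of this product and
contains a non-zero-divisor of it. Let $J_i$ be the kernel of
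$T \to B_i$. Since $\fm R'$ is the sum of its components in $B_1$ and
$B_2$, we have $J_1 + J_2 = \fn$.

Let $\fp_i \supset J_i$ be the contraction to $T$ of a minimal prime of
$B_i$. Then $\fp_i \neq \fn$, and the residue field of that minimal
prime is $\kappa(\fp_i)$. Let $v_i$ be a tangent direction of $\fp_i$.
As $v_i$ kills $J_i$, we can choose $u_1 \in J_2$ and $u_2 \in J_1$ with
$v_1(u_1) \neq 0$ and $v_2(u_2) \neq 0$.

Put $\sE = HH \otimes_{HH(R)} HH(R'/T)$. By \eqref{eqn:base}, we have
$\sE(B) = HH(B_1/T) \times HH(B_2/T)$. Let $\theta \in \pi_2\sE(B)$ have
second component zero and first component the image of
\[
u_1u_2 \in J_1/J_1^2 = \pi_2HH\left((T/J_1)/T\right).
\]
The map $T/J_1 \to B_1/\fm B_1$ factors through $T/\fn$, and $u_1u_2$
is zero in $\fn/\fn^2$. So $\theta$ maps to zero in $\pi_2\sE(L)$. By
the Mayer-Vietoris sequence, its image in $\pi_2\sE_{cdh}(B)$ lifts to
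$\pi_2\sE_{cdh}(R)$. By Corollary~\ref{cor:descent}$(i)$, it lifts
further to the class in $\pi_2\sE(R) = I/I^2$ of some $h \in I$.

Passing to stalks, $h$ and $\theta$ have the same image in $\pi_2\sE(F)$
for every residue field $F$ of $B$. They therefore have the same image
in
\[
\pi_2HH(\kappa(\fp_i)/T) = \fp_iT_{\fp_i}/\fp_i^2T_{\fp_i},
\qquad i = 1, 2.
\]
This says that $h - u_1u_2 \in \fp_1^2T_{\fp_1}$ and
$h \in \fp_2^2T_{\fp_2}$. Two applications of Lemma~\ref{lem:tangent}
give
\[
0 = \beta_h(v_1, v_2) = \beta_{u_1u_2}(v_1, v_2) = v_1(u_1)v_2(u_2),
\]
which is again a contradiction.
\end{proof}

\section{Hochschild homology and the blow-up of the closed point}
In this section, we measure how Hochschild classes vanish along the
exceptional divisor, and we dispose of rings of small dimension.

From now on, $(R, \fm, \kappa)$ is a Noetherian local ring of dimension
$d \ge 1$, and $y_1, \dots, y_e$ are minimal generators of $\fm$. They
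make $R$ an algebra over $S = \Z[y_1, \dots, y_e]$. We regard $\Z$ as
the $S$-algebra $S/(y_1, \dots, y_e)$, so that $- \otimes_S \Z$ is the
Koszul complex on the $y_i$. Let $Y \to X = \Spec R$ be the blow-up of
$\fm$, with exceptional divisor $E$. For $k \ge 1$, put
\[
Q_k = \RG\left(Y, \sO_Y((k-1)E)\right).
\]
The section $1$ defines a map $R \to Q_k$, which is an equivalence on
the punctured spectrum.

We grade $S$ by giving each $y_i$ weight one. Let $D$ be a graded
$S$-algebra generated over $D_0$ by the $y_i$, and let $D \to R$ be a
map of $S$-algebras. Then $HH(D)$ is graded by weight. We write
$HH(D)_{\ge k}$ for its submodule of weights at least $k$.

\begin{lem}\label{lem:weights}
$(i)$ The natural map $HH(D)_{\ge k} \otimes_D R \to HH_{cdh}(R)$
factors $HH(D)$-linearly through $HH(D)_{\ge k} \otimes_D Q_k$. \\
$(ii)$ Every class of weight greater than $e$ in
$\pi_*(HH(D) \otimes_S \Z)$ maps to zero in
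$\pi_*(HH_{cdh}(R) \otimes_S \Z)$.
\end{lem}
\begin{proof}
Let $W$ be the blow-up of $\Spec D$ along $(y_1, \dots, y_e)$, with
exceptional divisor $E_W$. There is a map $Y \to W$ under which $E_W$
pulls back to $E$. Let $\sH_W$ be the fiber of the map of Zariski
sheaves $HH_W \to HH_{E_W}$, and define $\sH_Y$ in the same way. The
fiber of $HH_{cdh}(Y) \to HH_{cdh}(E)$ is also the fiber of
$HH_{cdh}(R) \to HH_{cdh}(\kappa)$. So the natural map from
$HH(D)_{\ge 1} = \fib(HH(D) \to HH(D_0))$ factors as
\begin{equation}\label{eqn:factor}
HH(D)_{\ge 1} \to \RG(W, \sH_W) \to \RG(Y, \sH_Y) \to HH_{cdh}(R).
\end{equation}
The first of these maps respects weights.

The standard charts of $W$ and their intersections have the form
$\Spec C[s]$, where $C$ has weight zero and $s$ is one of the $y_i$. On
such a chart, $\sH_W$ is
\begin{equation}\label{eqn:chart}
HH(C) \otimes_{\Z} \left(s\Z[s] \oplus \Z[s]\,ds\right).
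\end{equation}
Multiplication by $s^{k-1}$ identifies \eqref{eqn:chart} with its part
of weights at least $k$. Hence $\RG(W, \sH_W(-(k-1)E_W))$ is the part of
$\RG(W, \sH_W)$ of weights at least $k$. The map
$HH(D)_{\ge k} \to \RG(Y, \sH_Y)$ thus lifts $HH(D)$-linearly to
$\RG(Y, \sH_Y(-(k-1)E))$. We obtain $(i)$ by composing with the
multiplication
\[
\RG\left(Y, \sH_Y(-(k-1)E)\right) \otimes_R Q_k \to \RG(Y, \sH_Y).
\]

In positive weights, \eqref{eqn:chart} agrees with $HH(C[s,s^{-1}])$.
The Koszul complex has its generators in weights at most $e$. So in
weights greater than $e$, the Koszul complex of \eqref{eqn:chart} agrees
with $HH(C[s,s^{-1}]) \otimes_S \Z = 0$. Therefore
$\RG(W, \sH_W) \otimes_S \Z$ vanishes in these weights, and $(ii)$
follows from \eqref{eqn:factor}.
\end{proof}

Part $(i)$ of the next result detects a singularity by a $(d+1)$-form,
as in \cite{CHW}. The twisted Koszul complex in its proof is the one
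used for the Brian\c{c}on-Skoda theorem in \cite{LiT} and \cite{MMRS}.

\begin{prop}\label{prop:small}
Suppose that $R$ is not regular. \\
$(i)$ If $R$ contains a field or $e \ge d+2$, then $R$ is not
$K_{d+2}$-regular. \\
$(ii)$ $R$ is not $K_{e+2}$-regular.
\end{prop}
\begin{proof}
If $R$ is $K_n$-regular and $a < n$, Theorem~\ref{thm:descent} shows
that
\begin{equation}\label{eqn:inj}
\pi_a(HH(R) \otimes_S \Z) \to \pi_a(HH_{cdh}(R) \otimes_S \Z)
\end{equation}
is injective. In each case we find a class in the kernel whose image in
$\pi_a(HH(R) \otimes_R \kappa)$ is not zero.

$(i)$ By \eqref{eqn:conormal}, we may number the $y_i$ so that there are
derivations $\delta_i : R \to \kappa$ dual to $y_1, \dots, y_{d+1}$.
Lemma~\ref{lem:contract} shows that $\eta = dy_1 \cdots dy_{d+1}$ is
not zero in $\pi_{d+1}(HH(R) \otimes_R \kappa)$. By
Lemma~\ref{lem:weights}$(i)$ with $D = S$, the map
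$\eta : R[d+1] \to HH_{cdh}(R)$ factors through $Q_{d+1}[d+1]$. So it
suffices to show that $1 = 0$ in $\pi_0(Q_{d+1} \otimes_S \Z)$.

The $y_i$ generate $\sO_Y(-E)$, so the Koszul differential makes the
sheaves $\bigwedge^i \Z^e \otimes \sO_Y(iE)$ into an exact complex. Let
$\sK$ be its subcomplex of terms with $0 \le i \le d$. It contains the
section $1$ and is contained in the Koszul complex
$\sO_Y(dE) \otimes_S \Z$. Moreover, $\sK \simeq {\mathcal Z}[d]$ for a
coherent sheaf ${\mathcal Z}$. Since the fibers of $Y \to X$ have
dimension less than $d$, we get $H^0(Y, \sK) = H^d(Y, {\mathcal Z}) = 0$.
This proves $(i)$.

$(ii)$ Write $\wh{R} = T/I$ with $(T, \fn)$ regular local of dimension
$e$. The first Koszul homology of $R$ is $I/\fn I \neq 0$. A cycle
representing a non-zero class has its coefficients in $\fm$. So there is
a relation $\sum a_{ij}y_iy_j = 0$ in $R$ whose lift to $T$ lies in
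$I \setminus \fn I$. Let $f = \sum A_{ij}y_iy_j$, where the $A_{ij}$ are
variables of weight zero. Put $D = S[A_{ij}]/(f)$ and map it to $R$ by
$A_{ij} \mapsto a_{ij}$.

The cotangent complex $L_{D/\Z}$ is
$D \cdot f \to \Omega^1_{S[A_{ij}]} \otimes D$, and
$df = \sum y_j\theta_j$ with forms $\theta_j$ of weight one. Let
$\epsilon_j$ denote the generators of the Koszul complex. Then
$f \otimes 1 - \sum \theta_j \otimes \epsilon_j$ is a cycle of weight two
and degree one in $L_{D/\Z} \otimes_S \Z$. The augmentation ideal of
$HH(D)$ maps to $L_{D/\Z}[1]$ with $2$-connective fiber, so this cycle
lifts to a class $\sigma \in \pi_2(HH(D) \otimes_S \Z)$ of weight two.
Its image under
\begin{equation}\label{eqn:sigma}
\pi_2(HH(R) \otimes_R \kappa) \to
\pi_2\left(HH(\wh{R}/T) \otimes_{\wh{R}} \kappa\right) = I/\fn I
\end{equation}
is the class of our relation, which is not zero.

By \eqref{eqn:conormal}, we may assume that there are derivations
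$R \to \kappa$ dual to $y_2, \dots, y_e$. The class
$dy_2 \cdots dy_e \cdot \sigma$ has degree and weight $e+1$. By
Lemma~\ref{lem:weights}$(ii)$, it lies in the kernel of \eqref{eqn:inj}.
Suppose that it is zero in $\pi_*(HH(R) \otimes_R \kappa)$. Applying the
operators of Lemma~\ref{lem:contract}, we find that $\sigma$ lies in
$\sum_i dy_i \cdot \pi_1(HH(R) \otimes_R \kappa)$. But \eqref{eqn:sigma}
kills this subgroup because $\pi_1HH(\wh{R}/T) = 0$. This contradiction
proves $(ii)$.
\end{proof}

\section{Injectivity and vanishing for local cohomology}
In this section, we study the maps $H^i_{\fm}(R) \to H^i_{\fm}(Q_k)$ and
complete the proof of the main theorem. We keep the notation of the
previous section. Local cohomology of a complex of $S$-modules is taken
with respect to $(y_1, \dots, y_e)$.

\begin{lem}\label{lem:socle}
If $R$ has depth $t \ge 1$ and is not regular, then
$H^t_{\fm}(R) \to H^t_{\fm}(Q_t)$ is not injective.
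\end{lem}
\begin{proof}
Since $t$ is the depth, the Koszul cohomology $H^t(y_1, \dots, y_e; R)$
is non-zero and injects into $H^t_{\fm}(R)$. Let $z = (z_J)_{|J| = t}$
be a cocycle with non-zero class. The $y_i$ are linearly independent
modulo $\fm^2$, so the reduction of $z$ in $\bigwedge^t \kappa^e$ has
zero exterior product with every basis vector. As $t < e$, this forces
all the $z_J$ to lie in $\fm$.

Let $U$ be the punctured spectrum and put $y_J = \prod_{i \in J} y_i$.
The class of $z$ in $H^t_{\fm}(R)$ is the boundary of the \v{C}ech class
$(z_J/y_J) \in H^{t-1}(U, \sO)$. On the intersection of the charts of
$Y$ indexed by $J$, the element $z_J/y_J$ is a section of
$\sO_Y((t-1)E)$. So the \v{C}ech class lifts to $H^{t-1}(Q_t)$, and its
boundary in $H^t_{\fm}(Q_t)$ is zero.
\end{proof}

Put $r = d$ if $R$ contains a field, and $r = d-1$ otherwise. Fix
$k \ge 1$ and let $\ov{\Lambda} = \Lambda/\Lambda^{\ge k}$. For a graded
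$\Lambda$-module $N$, let $\Ext^i_\Lambda(\ov{\Lambda}, N)_{-j}$ denote
the component defined by homomorphisms which lower the degree by $j$.
The next lemma is a form of the division lemma of de Rham and Saito
\cite{Saito}.

\begin{lem}\label{lem:division}
Assume that $\wh{R}$ is equidimensional. Let $V$ be a valuation ring
over $R$ and put $N = \pi_*(HH(R) \otimes_R V)$. Then
\[
\Ext^i_\Lambda(\ov{\Lambda}, N)_{-j} = 0
\quad \text{for } i \le r-k \text{ and } j \ge 0 .
\]
\end{lem}
\begin{proof}
The map $V \to V \otimes_R \wh{R}$ is faithfully flat. Choose a prime
over the maximal ideal of $V$ and a minimal prime below it, and dominate
the resulting local domain by a valuation ring. This gives a faithfully
flat extension of $V$ which is an $\wh{R}$-algebra. By flat base change,
we may assume that $V$ itself is an $\wh{R}$-algebra.

Write $\wh{R} = T/I$ with $T = C[[y_1, \dots, y_e]]$, where $C$ is a
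field if $R$ contains one and a Cohen ring otherwise. Let $\Omega$ be
the quotient of $\bigoplus_b \wh{R}\,dy_b$ by the gradients of the
elements of $I$. Let $\fp$ be the kernel of $T \to V$, and let
$\fq \subset \fp$ be a minimal prime of $I$. If some elements of $I$
have linearly independent gradients modulo $\fp$, the same holds modulo
$\fq$. They are then independent in $\fq T_{\fq}/\fq^2T_{\fq}$, so their
number is at most ${\rm ht}\,\fq = \dim T - d = e - r$. Hence the base
change of $\Omega$ to $V$, modulo torsion, is free of rank at least $r$.
We obtain derivations $\delta_1, \dots, \delta_r : R \to V$ such that
the linear forms $\ell_c = \sum_b \delta_c(y_b)\xi_b$ are part of a
system of coordinates of $V[\xi] = V[\xi_1, \dots, \xi_e]$.

Consider the complex $M$ with terms $M^a = V[\xi] \otimes_V N_a$ for
$a \ge 0$ and differential $\sum_b \xi_b\,dy_b$. By
Lemma~\ref{lem:contract}, each $\ell_c$ acts on $M$ by a null-homotopic
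map. So $M \simeq \RG_{(\ell_1, \dots, \ell_r)}(M)$. But the local
cohomology of each $M^a$ along $(\ell_1, \dots, \ell_r)$ is concentrated
in degree $r$. We conclude that $H^a(M) = 0$ for $a < r$.

The trivial $\Lambda$-module $\Z$ has the standard free resolution whose
$i$th term is generated in degree $i$ by the dual of
${\rm Sym}^i(\bigoplus_b \Z\xi_b)$. If $\Z$ is placed in degree $w$,
this resolution identifies $\Ext^i_\Lambda(\Z, N)_{-j}$ with the part of
$H^{w+i-j}(M)$ of degree $i$ in $\xi$. This group is zero when
$w \le k-1$, $i \le r-k$ and $j \ge 0$. The lemma follows because
$\ov{\Lambda}$ is a finite extension of trivial modules placed in
degrees at most $k-1$.
\end{proof}

\begin{prop}\label{prop:injective}
Assume that $R$ is $K_n$-regular and that $\wh{R}$ is equidimensional.
Then $H^i_{\fm}(R) \to H^i_{\fm}(Q_k)$ is injective for
\[
i \le c := \min(r-k,\ n-k-1).
\]
\end{prop}
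\begin{proof}
We may assume $c \ge 0$, so that $n \ge 2$. Let $P$ be the fiber of
$R \to Q_k$. We must show that $P \to R$ is zero on $H^i_{\fm}$ for
$i \le c$. By Corollary~\ref{cor:descent}$(iii)$, it is enough to show
this for the composite
\begin{equation}\label{eqn:composite}
P \to R \to \RG_{cdh}(X, \sO).
\end{equation}
We shall factor \eqref{eqn:composite} through a complex of $S$-modules
which has no cohomology in degrees $\le c$. Such a complex has no local
cohomology in these degrees either.

The map $P \to R \to HH_{cdh}(R)$ extends to an $HH(S)$-linear map on
$\Lambda \otimes_{\Z} P$. Since $S \otimes \Lambda^{\ge k}$ is contained
in $HH(S)_{\ge k}$, Lemma~\ref{lem:weights}$(i)$ shows that its
restriction to $\Lambda^{\ge k} \otimes_{\Z} P$ is null as a map of
$HH(S)$-modules. So it factors through $\ov{\Lambda} \otimes_{\Z} P$.

Let $\sO$ now denote the $cdh$-sheafified structure sheaf, and put
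\[
\sN = \tau_{<n}\left(HH(R) \otimes_R \sO\right).
\]
This is a $cdh$-sheaf of dg modules over $S \otimes \Lambda$, with
$\pi_0\sN = \sO$. The map $HH(R) \to \RG_{cdh}(X, \sN)$ factors through
$\tau_{<n}HH(R)$, and hence through $HH_{cdh}(R)$ by
Corollary~\ref{cor:descent}$(ii)$. We thus get an
$S \otimes \Lambda$-linear map
\[
\varphi : \ov{\Lambda} \otimes_{\Z} P \to \RG_{cdh}(X, \sN).
\]
Restricting $\varphi$ to $1 \otimes P$ and projecting $\sN$ to $\sO$
gives back \eqref{eqn:composite}.

Choose a graded free resolution $F_\bullet$ of $\ov{\Lambda}$ over
$\Lambda$ such that $F_i$ has a finite basis in degrees at most $k-1+i$,
and such that one basis element $u_0 \in F_0$ of degree zero maps to
$1$. It exists by the horseshoe lemma, applied to the resolutions of
$\Z$ used above. Then $\varphi$ is adjoint to a map from $P$ to the
$cdh$-hypercohomology of the total complex
$\Hom_\Lambda(F_\bullet, \sN)$.

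The $i$th column of this complex is a sum of shifted copies of $\sN$,
one for each basis element $u$ of $F_i$. Multiplication by $\Lambda^a$
sends $\tau_{>w}\sN$ into $\tau_{>w+a}\sN$. So the truncations
$\tau_{>\deg u}\sN$ of these copies together form a subcomplex. Let
$\Phi$ be the quotient. Evaluation at $u_0$ induces a map
$\Phi \to \sN/\tau_{>0}\sN \simeq \sO$, and \eqref{eqn:composite}
factors through $\RG_{cdh}(X, \Phi)$. It remains to show that the
cohomology sheaves of $\Phi$ vanish in degrees $\le c$.

Only finitely many columns contribute to each degree of $\Phi$. The
cohomology of the $i$th column lies in the total cohomological degrees
$i+j$ with $j \ge 0$, where it equals
$\Hom_\Lambda(F_i, \pi_*\sN)_{-j}$. The spectral sequence of the column
filtration reduces us to proving that
\begin{equation}\label{eqn:ext}
\Ext^i_\Lambda(\ov{\Lambda}, \pi_*\sN)_{-j} = 0
\quad \text{for } i \le c \text{ and } j \ge 0 .
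\end{equation}
This can be checked at a henselian valuation ring $V$ over $R$. In the
notation of Lemma~\ref{lem:division}, the stalk of $\pi_*\sN$ is
$N/N_{\ge n}$. That lemma gives
$\Ext^i_\Lambda(\ov{\Lambda}, N)_{-j} = 0$. We also have
$\Ext^{i+1}_\Lambda(\ov{\Lambda}, N_{\ge n})_{-j} = 0$, because
$F_{i+1}$ is generated in degrees at most $k+i < n$. The long exact
sequence now gives \eqref{eqn:ext}.
\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{thm:main}}]
Part $(i)$ is Theorem~\ref{thm:normal}. Together with (K1) and the fact
that $K_1$-regular rings are reduced, it gives $(ii)$ and $(iii)$ for
$t \le 1$. So let $t \ge 2$. Put $n = 2t+1$ if $R$ contains a field and
$n = 2t+2$ otherwise. Suppose that $R$ is universally catenary and
$K_n$-regular, but not regular.

Theorem~\ref{thm:normal}, applied to the localizations of $R$, shows
that $R$ is normal and hence a domain. By Ratliff's theorem
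\cite[Theorem~31.7]{Mat}, its completion is equidimensional. If
$r \ge 2t$, then Proposition~\ref{prop:injective} with $i = k = t$
contradicts Lemma~\ref{lem:socle}. Hence $r < 2t$, which means that
$d + 2 \le n$.

By Proposition~\ref{prop:small}$(i)$, we must then have $e = d+1$. So
$\wh{R}$ is a hypersurface and $d = t$. But now $e + 2 = t + 3 \le n$,
which contradicts Proposition~\ref{prop:small}$(ii)$.
\end{proof}

\end{document}
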